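\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}\newcommand{\cY}{\mathcal Y}
\newcommand{\cG}{\mathcal G}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\al}{\alpha}\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}\newcommand{\ph}{\varphi}
\newcommand{\bp}{\mathbf p}\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\Ran}{\operatorname{Ran}}\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
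\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Three-particle lattice Hamiltonians. Asymptotic completeness]
{On the spectrum of three-particle lattice Hamiltonians.\\
Asymptotic completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A class of operators $H$ describing three quasi-particles on $\Z^d$,
$d\ge2$, whose number may or may not be conserved, is studied. It
contains the discrete Schr\"odinger operators with arbitrary finite
range interactions, the three-magnon sector of the Heisenberg model, and
a Hamiltonian in a cut Fock space. The absence of singular continuous
spectrum is proved. The eigenvalues of $H$, embedded ones included, are
shown to accumulate at finitely many energies at most. The completeness
of the channel wave operators is established. No smallness of the
interaction and no spectral condition on the two-particle subsystems is
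required.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to prove asymptotic completeness for
Hamiltonians of three quasi-particles on a lattice. This is the
statement that every state orthogonal to the bound states breaks up, at
large times, into three free particles or into a bound pair and a free
particle.

For continuous Schr\"odinger operators the three-particle problem was
solved by Faddeev \cite{Fa}, under spectral conditions on the pairs, and
by Enss \cite{En}. The case of $N$ particles was settled by Sigal and
Soffer \cite{SS}, see also Graf \cite{Gr}. These proofs rest on the
kinetic energy being a quadratic form.

On a lattice this structure is lost. A collision changes the mean
velocity of a pair, so the usual monotone observables are not available
to exclude an unending sequence of collisions. Moreover, the spectrum of
a pair depends on its quasi-momentum. As the latter varies, eigenvalues
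run into thresholds, and threshold resonances cannot be excluded by
calling them exceptional.

Hepp \cite{He} constructed wave operators for the Heisenberg
ferromagnet. Their completeness was proved by Graf and Schenker
\cite{GS} for two magnons, and by Babbitt and Thomas \cite{BT} for the
exactly solvable chain. Zhukov \cite{Zh} treated weakly coupled lattice
particles. Derezi\'nski \cite{De} and G\'erard \cite{Ge} obtained Mourre
estimates for certain systems with non-quadratic dispersion. For the
difficulty of the completeness problem for such systems beyond two
particles we refer to \cite{GS,DG}.

The same difficulty appears when the number of particles is not
conserved. Completeness is known for a fixed atom and a bounded number
of bosons \cite{MS,Ge2}, and for the translation invariant massive
Nelson model below the two-boson threshold \cite{DyM}. Albeverio, Lakaev
and Rasulov \cite{ALR} studied a lattice Hamiltonian in Fock space with
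at most two bosons and a general two-boson energy $w(p,q)$. They located
its essential spectrum and showed that eigenvalues can accumulate at the
bottom of it (the Efimov effect). For lattice Schr\"odinger operators
this effect is studied in \cite{ALM}, and in a spectral gap in the
recent work \cite{La}. The nature of the essential spectrum is not
determined in \cite{ALR}.

Under a non-degeneracy condition on the free dispersion alone, which
holds for nearest-neighbour hopping in every dimension $d\ge2$ and at
every total quasi-momentum, we obtain the following results.

(i) The operator $H$ has no singular continuous spectrum, and the
limiting absorption principle holds.

(ii) The eigenvalues of $H$ can accumulate only at finitely many
energies. Thus Efimov-type accumulation is confined to a finite set,
inside the continuous spectrum as well as outside.

(iii) The channel wave operators exist and are complete.

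To our knowledge, (i) and (iii) were not known at arbitrary coupling
even for three particles in the Hubbard or Heisenberg model on $\Z^2$ or
$\Z^3$. We remark that the coefficients of $H$ are taken real-analytic,
which is more than is assumed in \cite{ALR}, and that the pair
interactions have finite rank at fixed quasi-momentum. We do not treat
$d=1$ or more than three particles.

The proof has two main steps. A free flight of duration $r$ between
collisions of different pairs costs a factor $r^{-\delta}$, in norms
that are insensitive to the spectrum of the pairs. So long chains of
distant collisions are improbable. A chain of bounded length, on the
other hand, can close up only at finitely many energies.

Several ideas come from elsewhere. We use Faddeev's equations and
Mourre's method \cite{Mo}. Stratifications were used to locate
thresholds by G\'erard and Nier \cite{GN}. Our thresholds are a version
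of the Landau singularities \cite{CN}, and the proof of their finiteness
resembles the Sard theorem of \cite{BDLS}. Lemma \ref{radon} is a
smoothing estimate for Radon transforms of the kind proved in
\cite{CNSW}. That repeated weak scattering can replace a non-trapping
condition is known for waves on conic manifolds \cite{BW}. The passage
from Lipschitz continuity to finiteness of the singular spectrum goes
back to the Friedrichs model \cite{PP}.

The paper is arranged as follows. Section 2 defines $H$ and states the
results. Section 3 deals with the two-particle operators and with finite
chains of collisions. Section 4 contains the main estimate for the free
motion. The Faddeev equations are solved in Section 5. Results (i) and
(ii) are proved in Section 6, and (iii) in Section 7. The examples and
some facts on definable sets are placed in Appendix A.

We use the following conventions. $\T^d=(\R/2\pi\Z)^d$ and $d\ge2$. A
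\emph{hypersurface} is a non-empty connected real-analytic submanifold
of $\T^d$ of codimension one, not necessarily closed. Scalar products
are linear in the second argument, and
$\langle x\rangle=(1+|x|^2)^{1/2}$. We write $z=E+i\eta$, and
$I_+=I+i(0,1]$ for a compact interval $I$. We fix a smooth function
$0\le\chi\le1$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
The letters $c,C$ denote positive constants.

\section{The operator $H$ and statement of the main results}

For $(k_1,k_2)\in(\T^d)^2$ put $k_3=-k_1-k_2$. The indices $\al,\beta$
run either over $\{1,2,3\}$ or over $\{1,2\}$. For $\al\ne\beta$ the
pair $(p,q)=(k_\al,k_\beta)$ is a system of coordinates on $(\T^d)^2$. A
function keeps its name when it is written in these coordinates. One
should think of $p$ as the momentum of the particle outside the pair
$\al$, and of $q$ as the internal momentum of that pair.

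Let $\cH=\cH_0\oplus\cH_1\oplus\cH_2$, where
$$
\dim\cH_0<\infty,\qquad
\cH_1=\bigoplus_\al L_2(\T^d;\C^{m_\al}),\qquad \cH_2=L_2((\T^d)^2),
$$
and $m_\al\ge0$. Let the functions $w:(\T^d)^2\to\R$ and
$a_\al:(\T^d)^2\to\C^{n_\al}$ be real-analytic, with $w$ non-constant.
Let $v_\al(p)$ be a real-analytic Hermitian matrix of size
$m_\al+n_\al$. Define
$A_\al:\cH\to\cK_\al=L_2(\T^d;\C^{m_\al+n_\al})$ by
$$
(A_\al f)(p)=\Big(f_{1\al}(p),\ \int_{\T^d}a_\al(p,q)f_2(p,q)\,dq\Big),
\qquad p=k_\al .
$$
Let $V_*$ be a self-adjoint operator of finite rank whose range consists
of smooth vectors. We set $H_0=0\oplus0\oplus w$,
$V_\al=A_\al^*v_\al A_\al$ and
\begin{equation}\label{H}
H=H_0+\sum_\al V_\al+V_*,\qquad H_\al=H_0+V_\al .
\end{equation}
These operators are bounded and self-adjoint. The resolvents of
$H,H_0,H_\al$ are denoted by $R(z),R_0(z),R_\al(z)$.

\begin{assumption}\label{A}
For all but finitely many $E\in\R$, and all $\al\ne\beta$, none of the
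following occurs in the coordinates $(p,q)=(k_\al,k_\beta)$:

(a) $w=E$ on $\{p\}\times\T^d$ for some $p$;

(b) $w=E$ and $\nabla_qw=0$ on $S\times\{q\}$ for some hypersurface $S$
and some $q$;

(c) $w=E$ on $S\times S'$ for some hypersurfaces $S,S'$.
\end{assumption}

This assumption is in force throughout the paper.

\begin{remark}
Let $w=\ep_1(k_1)+\ep_2(k_2)+\ep_3(k_3)$. Assumption \ref{A} holds for
all $d\ge2$ if
\begin{equation}\label{nn}
\ep_i(k)=c_i+\sum_{j=1}^dt_{ij}\cos(k^{(j)}+\theta_{ij}),\qquad
t_{ij}\ne0 .
\end{equation}
For $d\ge3$ it holds for a large class of analytic $\ep_i$ (see Lemma
\ref{examples}).
\end{remark}

We label the Fourier basis of $\cH_2$ by $x\in\Z^{2d}$. The characters
$e^{iy\cdot k_\al}$ form a sublattice $X_\al$, and
$X_\al\cap X_\beta=\{0\}$ for $\al\ne\beta$. The Fourier bases of
$\cK_\al$ and of the $\al$-th summand of $\cH_1$ are labelled by the
corresponding points of $X_\al$, and $\cH_0$ is placed at $x=0$. Put
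$\|f\|_s=\|\langle x\rangle^sf\|$. The corresponding spaces carry the
superscript $s$.

For each $\al$ fix some $\beta\ne\al$. On the sum of $\cH_2$ and the
$\al$-th summand of $\cH_1$, the operator $H_\al$ is the direct integral
over $p$ of the generalized Friedrichs models
$$
h_\al(p)=h_0(p)+A_\al(p)^*v_\al(p)A_\al(p),\qquad
h_0(p)=0\oplus w(p,\cdot),
$$
which act in $\C^{m_\al}\oplus L_2(\T^d)$. On the rest of $\cH$ it
vanishes.

\begin{definition}
The channel space $\cH_\al^b$ is the orthogonal complement of the
eigenvectors of $H_\al$ in $\int^\oplus\cH_{pp}(h_\al(p))\,dp$. Here
$\cH_{pp}$ denotes the closed span of the eigenvectors. The channel wave
operators are the strong limits
$$
\Omega_0^\pm=\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}\big|_{\cH_2},\qquad
\Omega_\al^\pm=\lim_{t\to\pm\infty}e^{itH}e^{-itH_\al}\big|_{\cH_\al^b}.
$$
\end{definition}

Thus $\cH_\al^b$ contains the bound states of the pair, whether
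isolated, embedded or at a threshold, except those whose energy does not
depend on $p$. Our main results are the following two theorems.

\begin{theorem}\label{spec}
There is a finite set $\cT\subset\R$ with the following properties.

(i) A compact interval $I$ disjoint from $\cT$ contains only finitely
many eigenvalues of $H$, counted with multiplicity.

(ii) If moreover $I$ contains no eigenvalue, then for every $s>1/2$
$$
\sup_{z\in I_+}\|\langle x\rangle^{-s}R(z)\langle x\rangle^{-s}\|<\infty .
$$
In particular, $H$ has no singular continuous spectrum.
\end{theorem}

\begin{theorem}\label{AC}
The channel wave operators exist, and for either sign
$$
\cH=\cH_{pp}(H)\oplus\Ran\Omega_0^\pm\oplus
\bigoplus_\al\Ran\Omega_\al^\pm .
$$
\end{theorem}

\begin{corollary}\label{cor}
Theorems \ref{spec} and \ref{AC} apply to the following systems, in the
first two cases at every total quasi-momentum $K\in\T^d$.

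(i) Three particles on $\Z^d$ with dispersions \eqref{nn} and arbitrary
translation invariant two- and three-particle interactions of finite
range. The particles may be distinguishable, bosons or fermions.

(ii) Three magnons in the spin $\frac12$ Heisenberg (XXZ) model on
$\Z^d$, with any anisotropy.

(iii) The operator of \cite{ALR} in
$\C\oplus L_2(\T^d)\oplus L_2^{\rm sym}((\T^d)^2)$, whose non-zero
entries are $H_{00}=u_0$, $H_{11}=u(p)$, $H_{22}=w(p,q)$,
$$
H_{01}f_1=\int v(q)f_1(q)\,dq,\qquad
(H_{12}f_2)(p)=\int v(q)f_2(p,q)\,dq,
$$
and the adjoints of the last two. Here $u,v,w$ are real-analytic, and
$w$ is symmetric, non-constant and satisfies Assumption \ref{A} for
$\al,\beta\in\{1,2\}$.
\end{corollary}

\begin{remark}
Accumulation of eigenvalues at points of $\cT$ does occur
\cite{ALR,ALM}. In cases (i) and (ii), integration over $K$ gives
asymptotic completeness for the full translation invariant Hamiltonian.
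\end{remark}

\section{Spectral properties of the two-particle operators}

Let $\cE$ be the finite set consisting of $0$, the critical values of
$w$, and the exceptional energies of Assumption \ref{A}. If
$E\notin\cE$, then $w(p,\cdot)\ne E$ almost everywhere, for every $p$.
Hence every solution of $h_\al(p)\ph=E\ph$ has the form
\begin{equation}\label{eig}
\ph=-(h_0(p)-E)^{-1}A_\al(p)^*\mathbf c,\qquad
\mathbf c=v_\al(p)A_\al(p)\ph\in\C^{m_\al+n_\al}.
\end{equation}
In particular the eigenspace is finite-dimensional. We define the
compact, possibly empty, set of \emph{velocities}
\begin{align*}
\cV_\al(p,E)={}&\{\nabla_pw(p,q):\ w(p,q)=E,\ \nabla_qw(p,q)=0\}\\
&\cup\{(\ph,\nabla_ph_\al(p)\ph):\ h_\al(p)\ph=E\ph,\ \|\ph\|=1\}.
\end{align*}

A \emph{chain} of length $n$ is a sequence $\al_1,\dots,\al_n$ with
$\al_j\ne\al_{j+1}$. For $\bp=(p_1,\dots,p_n)\in(\T^d)^n$ and $j<n$, let
$w_j(\bp)$ be the value of $w$ at the point where $k_{\al_j}=p_j$ and
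$k_{\al_{j+1}}=p_{j+1}$. Let $\cV(\bp,E)\subset\R^{dn}$ consist of the
gradients $\nabla w_j(\bp)$ for which $w_j(\bp)=E$, and of the vectors
whose $j$-th component, for some $j$, lies in $\cV_{\al_j}(p_j,E)$ and
whose other components vanish.

\begin{definition}
The threshold set $\cT_L$ is the union of $\cE$ and the set of
$E\notin\cE$ such that $0$ lies in the convex hull of $\cV(\bp,E)$, for
some chain of length at most $L$ and some $\bp$.
\end{definition}

\begin{lemma}\label{sard}
For every $L$ the set $\cT_L$ is finite.
\end{lemma}
\begin{proof}
We use the facts (D1), (D2) of Appendix A. The conditions that the
vector $\ph$ in \eqref{eig} be square integrable, normalized and an
eigenvector, as well as its velocity, are expressed by integrals of
subanalytic functions with parameters $p,E,\mathbf c$. So they are
definable. By Carath\'eodory's theorem it suffices to consider convex
combinations of $dL+1$ vectors. Hence $\cT_L$ is definable.

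If $\cT_L$ is infinite, it contains an interval. By definable choice, on
a smaller interval we have a fixed chain, a $C^1$ curve $\bp(E)$ and a
convex combination $\sum\theta_i\xi_i=0$. Here each $\xi_i$ is of a
fixed type and is produced, where applicable, by a $C^1$ function $q(E)$
or $\mathbf c(E)$. We claim that $\dot\bp\cdot\xi_i=1$ for each $i$,
which is a contradiction.

For the vectors involving only $w$ this follows by differentiating
$w_j(\bp(E))=E$ or $w(p_j(E),q(E))=E$. For an eigenvector, \eqref{eig}
shows that $\ph(E')\to\ph(E)$ almost everywhere as $E'\to E$. The norms
are equal to $1$, so the convergence is strong. It remains to divide
$$
(E'-E)(\ph(E),\ph(E'))=
\big(\ph(E),[h_{\al_j}(p_j(E'))-h_{\al_j}(p_j(E))]\ph(E')\big)
$$
by $E'-E$ and to pass to the limit.
\end{proof}

Let $E\notin\cE$, and suppose that $\ell\in\R^d$ satisfies
$\ell\cdot\xi>0$ for all $\xi\in\cV_\al(p_0,E)$. Choose $\kappa>0$ so
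large that
\begin{equation}\label{kappa}
\ell\cdot\nabla_pw(p_0,q)+\kappa|\nabla_qw(p_0,q)|^2>0
\quad\text{whenever } w(p_0,q)=E .
\end{equation}
Let $\phi_\zeta$ be the flow on $\T^d$ of the field
$\kappa\nabla_qw(p_0,\cdot)$. Let $U_\zeta$ act as
$f\mapsto(\det\phi_\zeta')^{1/2}f\circ\phi_\zeta$ on $L_2(\T^d)$ and as
the identity on $\C^{m_\al}$. By analyticity of the coefficients and of
the flow, the operators
$$
h(p,\zeta)=U_\zeta h_\al(p+\zeta\ell)U_\zeta^{-1},\qquad
A_\al(p+\zeta\ell)U_\zeta^{-1},\qquad U_\zeta A_\al(p+\zeta\ell)^*
$$
extend holomorphically, in norm, to small complex $\zeta$. Put
$M(p,\zeta)=\partial_\zeta h(p,\zeta)$.

\begin{lemma}\label{mourre}
There are $c,C>0$ such that for real $(p,\zeta,E')$ near $(p_0,0,E)$
$$
M(p,\zeta)+C(h(p,\zeta)-E')^2\ge c .
$$
\end{lemma}
\begin{proof}
By continuity it suffices to consider $h=h_\al(p_0)$, $M=M(p_0,0)$ and
$E'=E$. Up to an operator of finite rank, $M$ is multiplication by the
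function in \eqref{kappa}. If $h\ph=E\ph$, then for real $\zeta$
$$
(U_\zeta\ph,[h(p_0,\zeta)-h]\ph)
=([h_\al(p_0+\zeta\ell)-h]\ph,U_\zeta^{-1}\ph).
$$
Dividing by $\zeta\to0$ we get
$(\ph,M\ph)=\ell\cdot(\ph,\nabla_ph_\al(p_0)\ph)\ge c\|\ph\|^2$.

If the lemma fails, there are unit vectors $\ph_n$ with $(h-E)\ph_n\to0$
and $\limsup(\ph_n,M\ph_n)\le0$. We may assume that $\ph_n\to\ph$
weakly, so that $h\ph=E\ph$. The vectors $\ph_n'=\ph_n-\ph$ tend weakly
to zero, and $(h_0(p_0)-E)\ph_n'\to0$. By \eqref{kappa},
$(\ph_n',M\ph_n')\ge c\|\ph_n'\|^2+o(1)$. Therefore
$(\ph_n,M\ph_n)\ge c\|\ph\|^2+c\|\ph_n'\|^2+o(1)=c+o(1)$, a
contradiction.
\end{proof}

\begin{lemma}\label{lap}
If $I\cap\cT_1=\emptyset$ and $s>1/2$, then $R_0(z)$ and $R_\al(z)$ are
bounded from $\cH^s$ to $\cH^{-s}$, uniformly in $z\in I_+$.
\end{lemma}
\begin{proof}
We use Mourre's theorem \cite{Mo,ABG} in the following form. Let $T$ be
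bounded and self-adjoint, and let
$e^{i\zeta\mathcal A}Te^{-i\zeta\mathcal A}$ be of class $C^2$ in norm,
with derivative $M$ at $\zeta=0$. If $M+C(T-E)^2\ge c>0$, then
$\langle\mathcal A\rangle^{-s}(T-z)^{-1}\langle\mathcal A\rangle^{-s}$
is bounded for non-real $z$ near $E$.

Let $E\in I$. For every $p_0$ a vector $\ell$ as above exists, since $0$
is not in the convex hull of $\cV_\al(p_0,E)$. Patch the fields
$(\ell,\kappa\nabla_qw(p_0,\cdot))$ together by a finite partition of
unity $\{\chi_i(p)\}$. The resulting flow on $(\T^d)^2$ covers a flow in
the variable $p$. These two flows define a unitary group
$e^{i\zeta\mathcal A}$ on $\cH_2$ and on the $\al$-th summand of
$\cH_1$, which we extend by the identity. The conjugates of $H_\al$ are
of the same form as $H_\al$, with smooth coefficients. Their derivative
at $\zeta=0$ has the fibres $\sum_i\chi_i(p)M_i(p,0)$. So Lemma
\ref{mourre} and $E\ne0$ give the hypothesis of Mourre's theorem. For
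$H_0$ use the field $\nabla w$. Finally, $\mathcal A$ is a differential
operator of first order, so
$\|\langle\mathcal A\rangle^sf\|\le C\|f\|_s$ for $0\le s\le1$.
\end{proof}

The two-particle $t$-matrix is
\begin{equation}\label{tau}
\tau_\al(z)=v_\al-v_\al A_\al R_\al(z)A_\al^*v_\al .
\end{equation}
It is the operator of multiplication by a matrix $\tau_\al(p,z)$ in
$\cK_\al$.

\begin{lemma}\label{chain}
Let $I\cap\cT_L=\emptyset$ and fix a chain of length $n\le L$. Let
$\Psi(\bp,z)$ be a product containing, for each $j$, at most one entry
of $\tau_{\al_j}(p_j,z)$ and at most one factor $(w_j(\bp)-z)^{-1}$.
Then for all $k\ge0$, $z\in I_+$ and smooth $\ph$
$$
\Big|\partial_z^k\int\ph(\bp)\Psi(\bp,z)\,d\bp\Big|
\le C_k\|\ph\|_{C^{k+2L}} .
$$
\end{lemma}
\begin{proof}
By compactness we may assume that $\ph$ is supported near a point
$\bp^0$ and that $z$ is near a point $E\in I$. Choose
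$\bl=(\ell_1,\dots,\ell_n)$ with $\bl\cdot\xi>0$ on $\cV(\bp^0,E)$. We
claim that each factor of $\Psi(\bp+\zeta\bl,z)$ extends holomorphically
to the region
$$
\zeta=\zeta_1-i\zeta_2,\quad\zeta_2>0,\quad|\zeta|<\ep,\quad
|z-E|<\ep,\quad\Im z>-\ep\zeta_2 ,
$$
and is bounded there by $C/\zeta_2$, if $\ep$ is small.

For $(w_j-z)^{-1}$ this is clear: either $w_j(\bp^0)\ne E$, or
$\Im w_j(\bp+\zeta\bl)\le-c\zeta_2$. For $\tau_{\al_j}$ we insert
$U_\zeta^{-1}U_\zeta$ on both sides of the resolvent in \eqref{tau},
with $\ell=\ell_j$. It then suffices to bound $(h(p,\zeta)-z)^{-1}$. Let
$\|f\|=1$ and $\|(h(p,\zeta)-z)f\|\le\zeta_2$. Then
$\|(h(p,\zeta_1)-\Re z)f\|\le C\ep$, and Lemma \ref{mourre} gives
$$
-\Im(f,(h(p,\zeta)-z)f)=\Im z+\zeta_2(f,M(p,\zeta_1)f)+O(\zeta_2^2)
\ge c\zeta_2/2 .
$$
Thus $h(p,\zeta)-z$ is bounded below by a constant times $\zeta_2$. The
same holds for its adjoint, and the claim follows.

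Put $F_\ph(\zeta,z)=\int\ph(\bp)\Psi(\bp+\zeta\bl,z)\,d\bp$. For
$\Im z>0$ this function is holomorphic also near real $\zeta$.
Integration by parts for real $\zeta$, followed by analytic
continuation, gives $\partial_\zeta F_\ph=F_{-\bl\cdot\nabla\ph}$. There
are at most $2L-1$ factors, so Cauchy's estimate in $z$ yields
$$
|\partial_\zeta^m\partial_z^kF_\ph(-i\zeta_2,z)|
\le C\zeta_2^{-(2L-1+k)}\|\ph\|_{C^m},\qquad\Im z>0 .
$$
Now express $\partial_z^kF_\ph(0,z)$ by Taylor's formula at
$\zeta=-i\ep/2$, with integral remainder of order $m=k+2L$. The
remainder contains the factor $\zeta_2^{m-1}$, which cancels the
singularity.
\end{proof}

\section{The free motion between two collisions}

In this section $I$ is a compact interval disjoint from $\cE$, $E\in I$,
and $(p,q)=(k_\al,k_\beta)$ with $\al\ne\beta$. Constants may depend on
$I$, but \emph{exponents do not}. Let $\phi$ be a smooth function
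supported in $[1/2,2]$ with $\|\phi\|_{C^4}\le1$. For $\la\ge1$ set
$$
\Theta_\la=\int\phi(t/\la)e^{-it(w-E)}dt,\qquad
\mu_j=\la^{1/2}\langle\la(w-E)\rangle^{-j}.
$$
Then $|\Theta_\la|\le C\mu_2^2$. The function
$$
\chi_\rho=\big(1-\chi(|\nabla_pw|/\rho)\big)
\big(1-\chi(|\nabla_qw|/\rho)\big)
$$
removes the points at which one of the two pairs has a small relative
velocity. Lemmas \ref{radon} and \ref{scale} are trivial for bounded
$\la$, so in their proofs $\la$ is large.

\begin{lemma}\label{radon}
For every $N$ and all sufficiently small $\ep>0$, the integral operator
$\mathcal B$ in $L_2(\T^d)$ with kernel $\chi_\rho\Theta_\la$, where
$\rho=\la^{-\ep}$, has norm at most $C\rho^N$.
\end{lemma}
\begin{proof}
The kernel of $\mathcal B^*\mathcal B$ is
$\int\overline{(\chi_\rho\Theta_\la)(p,q)}\,
(\chi_\rho\Theta_\la)(p,q')\,dp$. Put $\sigma=\la^{-1/4}\le\rho$ and
$D=|\nabla_pw(p,q)\wedge\nabla_pw(p,q')|$. We split the integral by
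means of $\chi(D/\sigma)$.

Where $D\ge\sigma$, the phase $tw(p,q)-t'w(p,q')$, with
$t,t'\in[\la/2,2\la]$, has a gradient in $p$ of size at least
$c\la\sigma$. Each integration by parts gains
$(\la\sigma^2)^{-1}=\la^{-1/2}$. So this part of the kernel is
$O(\la^{-1})$.

In the other part we take absolute values. The points where $w(p,q)$ or
$w(p,q')$ differs from $E$ by more than $\sigma$ contribute
$O(\la^{-1})$. To the rest we apply the Schur test. For fixed $q$
consider
$$
F(p,q')=(w(p,q),w(p,q')).
$$
Its Jacobian is at least $|\nabla_pw(p,q)|\,|\nabla_qw(p,q')|\ge\rho^2$.
By the coarea formula the Schur integral is at most $C\rho^{-2}$ times
the supremum, over $q$ and $y$, of the $(2d-2)$-dimensional measure of
the set $\{F=y,\ g_1\ge\rho,\ g_0\le4\sigma\}$, where
\begin{align*}
g_0&=D+|w(p,q)-w(p,q')|,\\
g_1&=\min\{|\nabla_pw(p,q)|,\ |\nabla_qw(p,q')|,\ \dist(w(p,q),\cE)\}.
\end{align*}
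Lemma \ref{thin} bounds this measure by $C\rho^{2N+2}$ for small $\ep$,
and this proves the assertion, once we check that
$\{F=y,\ g_1>0,\ g_0=0\}$ has dimension less than $2d-2$.

Suppose it does not. Then $y=(e,e)$ with $e\notin\cE$, and $D=0$ on an
open piece of the manifold $\{(p,q'):p\in S,\ w(p,q')=e\}$, where $S$ is
a hypersurface contained in $\{w(\cdot,q)=e\}$. Since
$\nabla_qw(p,q')\ne0$, this piece is locally a graph, which expresses
one coordinate of $q'$ through $p\in S$ and the other coordinates. The
equality $D=0$ means that $\nabla_pw(p,q')$ is normal to $S$. So the
graph does not depend on $p\in S$. It is therefore a product of two
hypersurfaces, which contradicts Assumption \ref{A}(c).
\end{proof}

Write $\|f\|_{q,j}=\|(1-\Delta_q)^{j/2}f\|$. For an integer $k>d$ put
$$
[f]_q=\|\mu_1f\|+\la^{-1/2}\|f\|_{q,k+d},
$$
and define $[f]_p$ in the same way with derivatives in $p$.

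\begin{lemma}\label{scale}
There exist $k$ and $\delta\in(0,1)$ such that
$$
\Big|\iint f\,\overline{f'}\,\Theta_\la\,dp\,dq\Big|
\le C\la^{-2\delta}[f]_q[f']_p .
$$
\end{lemma}
\begin{proof}
Let $[f]_q=[f']_p=1$. Put $G(p)=\|f(p,\cdot)\|_{C^k}$. By Sobolev's
inequality, $\|G\|\le C\la^{1/2}$.

\emph{Step 1: replacement of $f$ by its values on the energy shell.} Let
$\la^{-1/4}\le\rho\le1$. We construct $f^\flat$ such that
\begin{equation}\label{flat}
\|f^\flat\|_{q,d}\le C\rho^{-2d}\la^{d/(2k)},\qquad
\|1_{\{|\nabla_qw|\ge\rho\}}\,\mu_2(f-f^\flat)\|
\le C\rho^{-3}\la^{-1/2}.
\end{equation}
Fix $p$, and set $Y=\nabla_qw/|\nabla_qw|^2$ and
$$
\omega=\big(1-\chi(2|\nabla_qw|/\rho)\big)\,
\chi\big(|w-E|/(c_0\rho^2)\big).
$$
If $c_0$ is small, the trajectories of $Y$ that start in the support of
$\omega$ stay in $\{|\nabla_qw|\ge\rho/4\}$ for times up to
$4c_0\rho^2$. There the derivatives of $Y$ of order $j$ are
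$O(\rho^{-1-j})$, and $w$ grows at unit speed. Let $\pi(q)$ be the point
reached from $q$ at time $E-w$, and put
$f^\flat=\omega\cdot(f\circ\pi)$. The derivatives of $\pi$ and $\omega$
of order $j$ are $O(\rho^{-2j})$. Hence
\begin{equation}\label{high}
\|f^\flat\|_{q,k}\le C\rho^{-2k}\la^{1/2}.
\end{equation}

Let $\Sigma$ be the image under $\pi$ of the support of $\omega$, with
the measure $d\nu=dS/|\nabla_qw|$. We use the flow time $\theta=w-E$,
$|\theta|\le2c_0\rho^2$, as a coordinate transversal to $\Sigma$. Since
$\operatorname{div}Y=O(\rho^{-2})$, the measure $dq$ is comparable with
$d\nu\,d\theta$. Also $|f-f\circ\pi|\le C\rho^{-1}|\theta|G(p)$.
Averaging over $|\theta|\le1/\la$ we obtain
$$
\int|f^\flat|^2dq\le C\rho^2\int_\Sigma|f|^2d\nu
\le C\rho^2\int\mu_1^2|f|^2dq+C\la^{-1}G(p)^2 .
$$
Integration over $p$ gives $\|f^\flat\|\le C$. Interpolation with
\eqref{high} yields the first bound in \eqref{flat}.

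On $\{|\nabla_qw|\ge\rho\}$ we have
$|f-f^\flat|\le C\rho^{-2}|w-E|G(p)$. Moreover,
$\mu_2|w-E|\le\mu_1/\la$. By the coarea formula and (D4), the integral
of $\mu_1^2$ over this set with respect to $q$ is at most $C/\rho$. This
gives the second bound.

From now on $\rho=\la^{-\ep}$, where $\ep\le1/12$ is so small that Lemma
\ref{radon} holds with $N=4d+1$.

\emph{Step 2: the region where one pair is slow.} There is $\rho_0>0$
such that $|\nabla_pw|+|\nabla_qw|\ge3\rho_0$ whenever
$\dist(w,I)\le\rho_0$. So $|\nabla_qw|\ge\rho_0$ on the set
$$
Z=\{|\nabla_pw|\le2\rho,\ |w-E|\le\rho\}.
$$
Apply Lemma \ref{thin} in the variable $q$, with $F=w$,
$g_0=|\nabla_pw|$ and $g_1=\min\{|\nabla_qw|,\dist(w,\cE)\}$. Its
hypothesis is Assumption \ref{A}(b) with $\al$ and $\beta$ exchanged.
Together with the coarea formula it gives
$$
\sup_p\int1_Z\,\mu_2^2\,dq\le C\rho^{2c_1}
$$
for some $c_1\in(0,1)$ independent of $I$. Now use Step 1 with $\rho_0$
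in place of $\rho$. The norm of $\sup_q|f^\flat|$ in $L_2(dp)$ is at
most $C\la^{d/(2k)}$. Where $|w-E|>\rho$ we have
$\mu_2\le\mu_1/(\la\rho)$. Consequently
$$
\|1_{\{|\nabla_pw|\le2\rho\}}\,\mu_2f\|
\le C\big(\rho^{c_1}\la^{d/(2k)}+\la^{-1/2}\big).
$$
The same estimate holds for $f'$ on $\{|\nabla_qw|\le2\rho\}$. By the
Schwarz inequality, the right-hand side therefore bounds the
contribution of $(1-\chi_\rho)\Theta_\la$.

\emph{Step 3: the remaining region.} In the integral against
$\chi_\rho\Theta_\la$ we replace $f$ by $f^\flat$, and $f'$ by the
analogous function $f'^\flat$. By \eqref{flat} the error is at most
$C\rho^{-3}\la^{-1/2}\le C\la^{-1/4}$. Expand
$$
f^\flat=\sum_ye^{iy\cdot q}g_y(p),\qquad
f'^\flat=\sum_ye^{iy\cdot p}g_y'(q).
$$
By \eqref{flat}, $\sum\|g_y\|$ and $\sum\|g_y'\|$ are at most
$C\rho^{-2d}\la^{d/(2k)}$. Each pair of terms gives a matrix element of
$\mathcal B$. So the integral is at most
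$C\rho^{N-4d}\la^{d/k}=C\rho\la^{d/k}$.

Choosing $k$ with $d/k\le c_1\ep/2$, we obtain the lemma with
$2\delta=c_1\ep/2$.
\end{proof}

Put $\cK=\bigoplus\cK_\al$, $A=(A_\al)$, $v=\bigoplus v_\al$ and
$\tau=\bigoplus\tau_\al$. Let $B(z)$ be the off-diagonal part of
$AR_0(z)A^*$. Its block $B_{\beta\al}(z)$ has the kernel
$a_\beta a_\al^*/(w-z)$. We measure a source $g\in\cK$ together with the
free wave which it emits:
$$
J(z)g=\big(g_\al,\ R_0(z)A_\al^*g_\al\big)_\al\in
\cY=\bigoplus_\al(\cK_\al\oplus\cH).
$$

The matrices of $H_0,A_\al,v_\al,V_*$ in the Fourier bases decay rapidly
in $|x-x'|$. Any operator $T$ with this property is bounded in all the
norms $\|\cdot\|_s$. With $S_\la=\chi(|x|/\la)$ it satisfies
\begin{equation}\label{comm}
\|[T,S_\la]f\|\le C_s\la^{s-1}\|f\|_{-s},\qquad s\in\R .
\end{equation}
Indeed, $|S_\la(x)-S_\la(x')|\le C|x-x'|/\la$, and this difference
vanishes unless $\langle x'\rangle$ and $\la$ agree within a factor
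$C\langle x-x'\rangle$.

From now on we fix $s$ with $1/2<s\le(1+\delta)/2$.

\begin{theorem}\label{split}
For $r\ge1$ and $z\in I_+$ there is a decomposition
$$
B(z)=b_r(z)+J(\bar z)^*\Gamma_r(z)J(z),\qquad
\|\Gamma_r(z)\|_{\cY^{-s}\to\cY^s}\le Cr^{-\delta}.
$$
Here $b_r(z)$ is entire in $z$, $\|\partial_z^jb_r\|\le C_jr^{j+1}$, and
$b_r=\Pi_rb_r\Pi_r$, where $\Pi_r$ is the projection onto $|x|\le Cr$ in
$\cK$.
\end{theorem}
\begin{proof}
We have $B_{\beta\al}(z)=i\int_0^\infty e^{itz}N(t)\,dt$, where $N(t)$
has the kernel $a_\beta a_\al^*e^{-itw}$. By non-stationary phase, the
matrix element of $N(t)$ between $x$ and $x'$ decays faster than any
power of $|x|+|x'|$ when $|x|+|x'|\ge C(1+t)$. Hence, for a large
constant $C_1$,
\begin{equation}\label{loc}
\|N(t)-S_{C_1\la}N(t)S_{C_1\la}\|_{\cK^{-s}\to\cK^s}
=O(\la^{-\infty}),\qquad0\le t\le2\la .
\end{equation}
Put $\phi_0(t)=\chi(t)-\chi(2t)$, so that
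$1=\chi(t/r)+\sum_\la\phi_0(t/\la)$ with $\la=2r,4r,\dots$. Define the
blocks of $b_r$ as
$$
i\int_0^\infty\chi(t/r)e^{itz}S_{C_1r}N(t)S_{C_1r}\,dt .
$$
This operator has the stated properties.

Consider the term with a given $\la$, and write $S=S_{C_1\la}$. Let
$g\in\cK_\al$, $u=R_0(z)A_\al^*g$ and $\mathcal N=\|g\|_{-s}+\|u\|_{-s}$.
Let $f$ be the $\cH_2$-component of
$$
A_\al^*Sg=(H_0-z)Su+[S,H_0]u+[A_\al^*,S]g .
$$
We have $\mu_1|w-z|\le(1+\la\eta)\la^{-1/2}$, $\mu_1\le\la^{1/2}$ and
$\|f\|_{q,k+d}\le C\|Sg\|$. So \eqref{comm} gives
$$
[f]_q\le C(1+\la\eta)\la^{s-1/2}\mathcal N .
$$
For $g'\in\cK_\beta$ we define $f'$ and $\mathcal N'$ likewise, with
$\bar z$ in place of $z$, and get the same bound for $[f']_p$. The
$C^4$-norm of $\phi_0(t)e^{-\la\eta t}$ is at most
$C(1+\la\eta)^{-2}$. By Lemma \ref{scale} and \eqref{loc},
$$
\Big|\int\phi_0(t/\la)e^{itz}(g',N(t)g)\,dt\Big|
\le C\la^{2s-1-2\delta}\mathcal N\mathcal N'
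\le C\la^{-\delta}\mathcal N\mathcal N' .
$$
Summing over $\la$ and over the blocks, and using \eqref{loc} once more,
we find
$$
|(g',(B-b_r)g)|\le Cr^{-\delta}\|J(\bar z)g'\|_{-s}\|J(z)g\|_{-s}.
$$
Thus the left-hand side defines a bounded form on a product of two
subspaces of the Hilbert space $\cY^{-s}$. Extend it by continuity, and
by zero on the orthogonal complements. This defines $\Gamma_r(z)$.
\end{proof}

\section{The Faddeev equations}

Fix an integer $L\ge31/\delta$ and put $\cT=\cT_{L+2}$. This set is
finite by Lemma \ref{sard}. In this section $I$ is a compact interval
disjoint from $\cT$, and all bounds are uniform in $z\in I_+$.

The resolvent identity gives
\begin{equation}\label{ident}
R_0A_\al^*\tau_\al=R_\al A_\al^*v_\al,\quad
\tau_\al A_\al R_0=v_\al A_\al R_\al,\quad
R_0A_\al^*\tau_\al A_\al R_0=R_0-R_\al .
\end{equation}
By \eqref{tau}, \eqref{ident} and Lemma \ref{lap}, the operator
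$T(z)=J(z)\tau(z)J(\bar z)^*$ is bounded from $\cY^s$ to $\cY^{-s}$.
Choose $r_0$ such that $\|T\|\,\|\Gamma_r\|\le1/2$ for $r\ge r_0$. Put
$B_r=B-b_r$. Then
\begin{equation}\label{series}
J(z)\,\tau(B_r\tau)^n\,J(\bar z)^*=T(\Gamma_rT)^n .
\end{equation}
For $M_r^{n}=\sum_{j<n}(-\tau B_r)^j\tau$ define an operator in
$\cK\oplus\cH$ by
$$
\cG_r^n=\begin{pmatrix}M_r^n&M_r^nAR_0\\
-R_0A^*M_r^n&R_0-R_0A^*M_r^nAR_0\end{pmatrix}.
$$
By \eqref{series} it has a limit $\cG_r$ as $n\to\infty$, and
\begin{equation}\label{G}
\|\cG_r\|_{s\to-s}\le C,\qquad
\|\cG_r-\cG_r^L\|_{s\to-s}\le Cr^{-\delta L}.
\end{equation}

We now add an absorbing term to $H$. Let $P$ be the orthogonal
projection onto the span of $\Ran V_*$ and $\Ran A^*v\Pi_{r_0}$. It has
finite rank and its range consists of smooth vectors. Set
$$
\widetilde R(z)=(H-iP-z)^{-1},\qquad W=V_*-iP,\qquad\cW_r=b_r\oplus W .
$$
For $(\gamma,f)\in\cK^s\oplus\cH^s$ define $\cX(\gamma,f)=(g,u)$ by
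$$
u=\widetilde R(z)(f-A^*v\gamma),\qquad g=v(Au+\gamma).
$$
With $f_0=f-Wu$ we have $u=R_0f_0-R_0A^*g$. Insert this into the formula
for $g$ and use $\tau_\al A_\al R_0A_\al^*v_\al=v_\al-\tau_\al$. We
obtain the Faddeev equations
$$
g=\tau(\gamma_0+AR_0f_0-B_rg),\qquad\gamma_0=\gamma-b_rg .
$$
They can be written as
\begin{equation}\label{Y}
g=\tau J(\bar z)^*y,\qquad
y=(\gamma_{0\al},f_0)_\al-\Gamma_rJ(z)g\in\cY^s .
\end{equation}
Since $J(z)g=Ty$, we have
$y=(1+\Gamma_rT)^{-1}(\gamma_{0\al},f_0)_\al$ for $r\ge r_0$. Hence
$(g,u)=\cG_r(\gamma_0,f_0)$, that is,
\begin{equation}\label{X}
\cX=\cG_r(1-\cW_r\cX).
\end{equation}

\begin{lemma}\label{apriori}
We have $\|\widetilde R(z)f\|_{-s}\le C\|f\|_s$. Moreover,
\begin{equation}\label{rep}
\widetilde R(z)f=R_0(z)f^{(0)}+\sum_\al R_\al(z)f^{(\al)},
\end{equation}
where the vectors $f^{(0)},f^{(\al)}$ depend on $z$ and their norms in
$\cH^s$ are at most $C\|f\|_s$.
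\end{lemma}
\begin{proof}
Take $\gamma=0$ and $r=r_0$. By the choice of $P$ we have
$\Pi_{r_0}g=\Pi_{r_0}vAPu$ and $Wu=WPu$. Therefore
$$
\|u\|_{-s}+\|y\|_s\le C(\|\gamma_0\|_s+\|f_0\|_s)\le C(\|f\|_s+\|Pu\|).
$$
On the other hand,
\begin{equation}\label{diss}
\eta\|u\|^2+\|Pu\|^2=\Im(f,u)\le\|f\|_s\|u\|_{-s}.
\end{equation}
Together these give $\|u\|_{-s}+\|y\|_s+\|f_0\|_s\le C\|f\|_s$. Write
$y=(\gamma_\al',f_\al')_\al$. By \eqref{Y} and \eqref{ident},
$$
R_0A_\al^*g_\al=R_\al A_\al^*v_\al\gamma_\al'+(R_0-R_\al)f_\al' .
$$
Inserting this into $u=R_0f_0-R_0A^*g$ we get \eqref{rep}.
\end{proof}

\begin{lemma}\label{lip}
The matrix function $F(z)=P\widetilde R(z)P$ on $\Ran P$ is Lipschitz
continuous on $I_+$.
\end{lemma}
\begin{proof}
Since $F$ is holomorphic, it suffices to bound $\partial F$, where
$\partial=\partial/\partial E$. We fix $\eta$ and use supremum norms
over $E\in I$. Let $X,G,G^L$ be the compressions of
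$\cX,\cG_r,\cG_r^L$ to the finite-dimensional space
$\Ran(\Pi_r\oplus P)$, on which $\cW=\cW_r$ acts. Then $F$ is a block of
$X$. Since $s\le1$, Lemma \ref{apriori}, \eqref{G} and Theorem
\ref{split} give
$$
\|X\|+\|G\|+\|G^L\|\le Cr^2,\qquad\|G-G^L\|\le Cr^{-29},\qquad
\|\partial^j\cW\|\le Cr^{j+1}.
$$

Substitute $B_r=B-b_r$ in $G^L$. Apart from $PR_0P$, every term is a
product of factors $b_r$ and of blocks $\tau(B\tau)^j$, $j<L$. Each
block is flanked on the left by $\Pi_r$ or $PR_0A^*$, and on the right
by $\Pi_r$ or $AR_0P$. The matrix elements of these blocks and of
$PR_0P$ are, up to powers of $1/z$, sums of integrals as in Lemma
\ref{chain}. The chains have length at most $L+2$, and the test
functions satisfy $\|\ph\|_{C^m}\le C_mr^m$. By the Leibniz rule,
$\|\partial^kG^L\|\le C_kr^{k+m_0}$ for all $k$, with $m_0$ independent
of $k$. The Landau--Kolmogorov inequality
$$
\|\partial^jG^L\|\le C\big(\|G^L\|+
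\|G^L\|^{1-j/k}\|\partial^kG^L\|^{j/k}\big),
$$
with $k$ large, improves this to $\|\partial^jG^L\|\le Cr^{3+j}$ for
$j=1,2$.

By \eqref{X}, $X=G-G\cW X$. Hence $(1+G\cW)(1-X\cW)=1$ and
$\|(1+G\cW)^{-1}\|\le Cr^3$. So for large $r$ the inverse
$Q=(1+G^L\cW)^{-1}$ exists and $\|Q\|\le Cr^3$. For $X^L=QG^L$ we obtain
$$
\|X-X^L\|=\|Q(G-G^L)(1-\cW X)\|\le Cr^{-23}.
$$
Further, $\|\partial^j(G^L\cW)\|\le Cr^{4+j}$ for $j=1,2$. This gives
$\|\partial Q\|\le Cr^{11}$, $\|\partial^2Q\|\le Cr^{19}$ and
$\|\partial^2X^L\|\le Cr^{21}$.

Let $F_r$ be the block of $X^L$ that corresponds to $F$. Interpolating
between the bounds $Cr^{-23}$ and $Cr^{21}$ we find
$\|\partial(F_{2r}-F_r)\|\le Cr^{-1}$. Since $F_r\to F$, summation over
dyadic values of $r$ bounds $\partial F$, uniformly in $\eta$.
\end{proof}

\section{The finiteness of the point spectrum and the absence of
singular continuous spectrum}

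{\bf Proof of Theorem \ref{spec}.} Let $I\cap\cT=\emptyset$. By Lemma
\ref{lip}, $F$ extends continuously to $I$. The identity
$R=\widetilde R-i\widetilde RPR$ gives $(1+iF)PR=P\widetilde R$. Hence,
whenever $1+iF(z)$ is invertible,
\begin{equation}\label{R}
R(z)=\widetilde R(z)-i\widetilde R(z)P(1+iF(z))^{-1}P\widetilde R(z).
\end{equation}
Let $\mathcal S$ be the set of $E\in I$ at which $1+iF(E)$ is not
invertible. Near any other point of $I$, \eqref{R} and Lemma
\ref{apriori} show that $R(z)$ is bounded from $\cH^s$ to $\cH^{-s}$.
The spectrum is therefore purely absolutely continuous there.

Let $E\in\mathcal S$. Choose a unit vector $f\in\Ran P$ with $F(E)f=if$,
and put $u_\eta=\widetilde R(E+i\eta)f$. By \eqref{diss},
$$
\eta\|u_\eta\|^2=\Im(f,F(E+i\eta)f)-\|F(E+i\eta)f\|^2 .
$$
The right-hand side vanishes at $\eta=0$. By Lemma \ref{lip} it is at
most $C\eta$, with $C$ independent of $E$. So $u_\eta$ has a weak limit
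point $u$ as $\eta\to0$, and
$$
\|u\|^2\le C,\qquad Pu=if,\qquad(H-E)u=f+iPu=0 .
$$
Thus $E$ is an eigenvalue, with a normalized eigenvector $\psi_E$ such
that $\|P\psi_E\|^2\ge1/C$. These eigenvectors are mutually orthogonal.
By Bessel's inequality $\mathcal S$ has at most
$C\operatorname{rank}P$ points.

Finally, suppose that $Hu=Eu$ with $E\in I$ and $Pu=0$. For $f\in\cH^s$,
\eqref{diss} and Lemma \ref{apriori} give
$$
|(u,f)|=\eta\,|(u,\widetilde R(E+i\eta)f)|
\le C\eta^{1/2}\|u\|\,\|f\|_s .
$$
Hence $u=0$, and every multiplicity is at most $\operatorname{rank}P$.
This proves (i) and (ii), since $s$ can be taken arbitrarily close to
$1/2$. The singular spectrum lies in a countable set, so it has no
continuous part.\qed

\section{Asymptotic completeness}

The operator $-H$ is again of the form \eqref{H}. It therefore suffices
to consider $t\to+\infty$, and we drop the sign.

\begin{lemma}\label{exist}
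The operators $\Omega_0,\Omega_\al$ exist, and their ranges are
orthogonal to each other and to $\cH_{pp}(H)$. On the orthogonal
complement of $\cH_{pp}(H_\al)$ the strong limit $W_\al$ of
$e^{itH}e^{-itH_\al}$ exists, and
$\Ran W_\al=\Ran\Omega_0\oplus\Ran\Omega_\al$.
\end{lemma}
\begin{proof}
\emph{The free channel.} By Assumption \ref{A}(a) and analyticity,
$\nabla_qw\ne0$ almost everywhere in each of our coordinate systems. Let
$f\in\cH_2$ be smooth and supported where none of these gradients
vanishes. Such $f$ are dense. By non-stationary phase,
$\|(H-H_0)e^{-itH_0}f\|=O(t^{-\infty})$, so $\Omega_0$ exists by Cook's
criterion. For the same reason, the part of $e^{-itH_0}f$ within any
fixed distance of $X_\al$ tends to zero.

\emph{The two-cluster channels.} The set of $(p,E)$ such that
$E\notin\cE$ is an eigenvalue of $h_\al(p)$ is definable, as in Lemma
\ref{sard}. Its fibres over $p$ are countable, hence finite. By (D1),
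outside a null set of $p$ it is a finite union of graphs of analytic
functions $e(p)$ on connected open sets. Moreover, we may choose
orthonormal bases of the eigenspaces of the form \eqref{eig} with
analytic $\mathbf c(p)$. Constant branches, and eigenvalues in $\cE$,
contribute only to $\cH_{pp}(H_\al)$. So the span of the vectors
$\psi=\vartheta(p)\ph(p)$ is dense in $\cH_\al^b$, where $\ph(p)$ is one
of these eigenvectors and $\vartheta$ is smooth and supported in a small
ball on which $\nabla e\ne0$.

We claim that $\psi\in\cH^{\sigma}$ for some $\sigma>0$. The
$\cH_2$-component of $\ph$ is a locally square integrable quotient
$b/g$, where $b$ and $g=w-e$ are analytic. By resolution of
singularities \cite{BM} we may make $|b|^2$, $g$ and the Jacobian
simultaneously monomial. Integrability then becomes a finite system of
strict inequalities for the exponents. So $b|g|^{-1-c}$ is square
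integrable over the support of $\vartheta$ for some $c\in(0,1)$. Replace
$b/g$ by $bg/(g^2+\epsilon^2)$. This changes $\psi$ by $O(\epsilon^c)$
and gives a vector whose norm in $\cH^1$ is $O(\epsilon^{-2})$. Hence
$\|1_{\{|x|>r\}}\psi\|\le C(\epsilon^c+\epsilon^{-2}/r)$, and the claim
follows by choosing $\epsilon=r^{-1/3}$.

Extend $e$ smoothly from a neighbourhood of the support of $\vartheta$
to $\T^d$. Let $\vartheta_1$ be a smooth function, equal to $1$ on that
support and supported where $\nabla e\ne0$. For small $\ep>0$ put
$$
\psi(t)=e^{-ite(p)}\vartheta_1(p)S_{\ep t}\psi .
$$
Then $\psi(t)-e^{-itH_\al}\psi\to0$. Since $(H_\al-e)\psi=0$,
\eqref{comm} gives
$$
\|(H_\al-i\partial_t)\psi(t)\|\le
\|[H_\al-e,S_{\ep t}]\psi\|+\|(\partial_tS_{\ep t})\psi\|
\le Ct^{-1-\sigma}.
$$
The vector $S_{\ep t}\psi$ is a trigonometric polynomial of degree at
most $2\ep t$. The operators $A_\beta$, $\beta\ne\al$, and $V_*$
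integrate over $p$. For small $\ep$ non-stationary phase therefore gives
$\|(H-H_\al)\psi(t)\|=O(t^{-\infty})$. So $e^{itH}\psi(t)$ converges,
and $\Omega_\al$ exists.

\emph{Orthogonality.} The vector $e^{-itH_\al}\psi=e^{-ite(p)}\psi$
tends weakly to zero. The norm of its part at distance more than $r$
from $X_\al$ does not depend on $t$, and is small for large $r$. The
$r$-neighbourhoods of $X_\al$ and $X_\beta$ meet in a finite set. Hence
the scalar products between the evolutions in different channels tend to
zero, and the ranges are orthogonal. They are orthogonal to
$\cH_{pp}(H)$ by the intertwining property.

\emph{The limit $W_\al$.} For almost every $p$ the function
$w(p,\cdot)$ is non-constant, and so has finitely many critical values.
The commutator of $h_\al(p)$ with the generator of the flow of
$\nabla_qw$ equals $|\nabla_qw|^2$ up to an operator of finite rank. By
Mourre's theory \cite{Mo,ABG}, $h_\al(p)$ has no singular continuous
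spectrum. By the Kato--Rosenblum theorem \cite{RS}, the wave operator of
the pair $h_\al(p),h_0(p)$ exists and is complete. Integrating over $p$
we find
$$
\cH_{pp}(H_\al)^\perp=\cH_\al^b\oplus
\Ran\Big(\lim_{t\to\infty}e^{itH_\al}e^{-itH_0}\big|_{\cH_2}\Big).
$$
The chain rule for wave operators completes the proof.
\end{proof}

{\bf Proof of Theorem \ref{AC}.} Let $\psi$ be orthogonal to the ranges
of all channel wave operators. We have to show that
$\psi\in\cH_{pp}(H)$. By Theorem \ref{spec} it suffices to prove
$(\psi,1_I(H)f)=0$ for every $f\in\cH^s$ and every compact interval $I$
that contains neither eigenvalues nor points of $\cT$.

We have $R(z)f=\widetilde R(z)(f-iPR(z)f)$, and $PR(z)f$ is bounded in
$\cH^s$ by Theorem \ref{spec}. So Lemma \ref{apriori} gives
\begin{equation}\label{rep2}
R(z)f=\sum_\al R_\al(z)f^{(\al)}(z),\qquad
\|f^{(\al)}(z)\|_s\le C,\quad z\in I_+ .
\end{equation}
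In this proof $\al$ also takes the value $0$, and $W_0=\Omega_0$.

Fix $s'\in(1/2,s)$ and $r\ge1$. The part $f'$ of $f^{(\al)}(z)$ in
$|x|>r$ satisfies $\|f'\|_{s'}\le Cr^{s'-s}$. By Lemma \ref{lap},
$$
\eta\|R_\al(z)f'\|^2=\Im(f',R_\al(z)f')\le Cr^{2(s'-s)} .
$$
The remaining part is a combination, with bounded coefficients, of the
finitely many basis vectors $\ph$ with $|x|\le r$. Let $I'$ be a
slightly larger interval disjoint from $\cT$, and put
$\ph_\al=1_{I'}(H_\al)\ph$. By Lemma \ref{lap} this vector lies in the
domain of $W_\al$. The closed span of the ranges of the wave operators
reduces $H$, so $(R(z)\psi,R(z)W_\al\ph_\al)=0$. Thus \eqref{rep2} gives
$$
\eta|(R(z)\psi,R(z)f)|\le C\eta^{1/2}\|R(z)\psi\|
\Big(r^{s'-s}+\sum_{\al,\ph}\eta^{1/2}
\|R_\al(z)\ph-R(z)W_\al\ph_\al\|\Big).
$$

We integrate over $E\in I$ and use the Schwarz inequality. Note that
$\eta\int_\R\|R(z)\psi\|^2dE=\pi\|\psi\|^2$ and that
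$R_\al(z)(\ph-\ph_\al)$ is bounded on $I_+$. By Plancherel's theorem,
\begin{multline*}
\frac\eta\pi\int_\R\|R_\al(z)\ph_\al-R(z)W_\al\ph_\al\|^2dE\\
=2\eta\int_0^\infty e^{-2\eta t}
\|e^{-itH_\al}\ph_\al-e^{-itH}W_\al\ph_\al\|^2dt ,
\end{multline*}
which tends to zero with $\eta$. Stone's formula now yields
$$
|(\psi,1_I(H)f)|=\lim_{\eta\to0}\frac\eta\pi
\Big|\int_I(R(z)\psi,R(z)f)\,dE\Big|\le Cr^{s'-s}.
$$
Letting $r\to\infty$ completes the proof.\qed

\appendix
\section{}

\begin{lemma}\label{examples}
Let $w=\ep_1(k_1)+\ep_2(k_2)+\ep_3(k_3)$ with real-analytic $\ep_i$.
Assumption \ref{A} holds in each of the following cases.

(i) $d\ge3$, no Hessian determinant $\det\ep_i''$ vanishes identically,
and no gradient $\nabla\ep_i$ is constant on a hypersurface.

(ii) $d\ge2$ and the $\ep_i$ are given by \eqref{nn}.
\end{lemma}
\begin{proof}
The functions \eqref{nn} satisfy the conditions on the Hessian and the
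gradient in (i) for all $d\ge2$. By symmetry it suffices to consider
$w=\ep_1(p)+\ep_2(q)+\ep_3(-p-q)$.

If $w(p,\cdot)$ is constant for two values of $p$, their difference is a
period of $\ep_3$. The group of periods is finite, because
$\det\ep_3''\not\equiv0$. So (a) occurs for finitely many $E$. In case
(b), $\nabla\ep_3$ would be constant on $-S-q$, which is excluded.

Suppose that (c) occurs and $d\ge3$. Differentiation shows that
$\ep_3''(-p-q)$ vanishes on $T_pS\times T_qS'$, so its rank is at most
$2$. Hence $S+S'$ has no interior points. This forces $T_pS=T_qS'$ for
all $p\in S$ and $q\in S'$. So $S$ and $S'$ are pieces of parallel
hyperplanes. The function $\ep_3$ is affine on the hyperplane containing
$-S-S'$, and being bounded it is constant there. Then $\ep_1$ and
$\ep_2$ are constant on $S$ and $S'$, respectively. A hyperplane on
which $\ep_i$ is constant lies in $\{\det\ep_i''=0\}$, and this set has
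finite $(d-1)$-dimensional measure in $\T^d$. So there are finitely many
such hyperplanes, and finitely many $E$.

Suppose that (c) occurs, $d=2$, and \eqref{nn} holds. On $S\times S'$
the sum
$$
\sum_{j=1}^2t_{3j}\cos(p^{(j)}+q^{(j)}-\theta_{3j})
$$
is a function of $p$ plus a function of $q$. We regard its terms as
elements of the tensor product of the functions on $S$ and on $S'$, both
taken modulo constants. The $j$-th term vanishes if $p^{(j)}$ or
$q^{(j)}$ is constant, and has rank two otherwise.

If both terms vanish, then up to a renumbering of the axes $p^{(1)}$ is
constant on $S$ and $q^{(2)}$ is constant on $S'$. Since $w$ does not
depend on $p^{(2)}$, the two cosines containing $p^{(2)}$ cancel. This
determines $q^{(2)}$. In the same way $p^{(1)}$ is determined, and so is
$E$.

Otherwise two tensors of rank two cancel. Then
$(\cos p^{(2)},\sin p^{(2)})$ is an invertible affine function of
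$(\cos p^{(1)},\sin p^{(1)})$ on $S$. An invertible affine map that
takes an arc of the unit circle into the unit circle is orthogonal. So
$p^{(2)}=\pm p^{(1)}+{\rm const}$ on $S$, and similarly on $S'$. By
analyticity $w=E$ on the product of these two closed lines. Averaging
over it we get $E=c_1+c_2+c_3$.
\end{proof}

{\bf Proof of Corollary \ref{cor}.} (i) The total quasi-momentum only
shifts the phases $\theta_{3j}$. A pair interaction of finite range is a
matrix $v_\al(p)$, indexed by finitely many relative positions $y$,
whose entries are trigonometric polynomials. So it has the form $V_\al$
with $m_\al=0$ and $a_\al=(e^{iy\cdot q})_y$. The three-particle
interaction is $V_*$. Permutations of identical particles commute with
$H$ and permute the channels, so the results pass to the symmetric and
antisymmetric subspaces.

(ii) Magnons are bosons with a hard core, nearest-neighbour hopping and
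nearest-neighbour pair potentials $U_\al$. Let $Q_\al$ be the projection
onto the configurations in which the particles of the pair $\al$ are at
different sites, and let $Q=Q_1Q_2Q_3$. Take
$$
H=Q\Big(H_0+\sum_\al U_\al\Big)Q,\qquad
V_\al=Q_\al(H_0+U_\al)Q_\al-H_0 .
$$
The operators $V_\al$ are as in (i), and $H-H_0-\sum V_\al$ has finite
rank at fixed $K$. The forbidden configurations lie in the kernels of
$H$ and $H_\al$, so they add no scattering states.

(iii) Let $\al\in\{1,2\}$, $\cH_0=\C$, $m_\al=n_\al=1$,
$a_\al=v(q)/\sqrt2$ and
$v_\al(p)=\left(\begin{smallmatrix}u(p)&1\\1&0\end{smallmatrix}\right)$.
Let $V_*$ consist of $u_0$ and of the couplings by $v/\sqrt2$ between
$\cH_0$ and the two summands of $\cH_1$. The map
$(f_0,f_1,f_2)\mapsto(f_0,f_1/\sqrt2,f_1/\sqrt2,f_2)$ identifies the
operator of \cite{ALR} with the restriction of $H$ to the vectors that
are invariant under the exchange $1\leftrightarrow2$.\qed

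\medskip
We now state the facts on definable sets that were used above. The torus
is identified with a cube. \emph{Subanalytic} means globally
subanalytic, and \emph{definable} refers to the structure
$\R_{\rm an,exp}$. Both classes of sets are closed under Boolean
operations and projections, and the second contains the first.

(D1) A definable subset of $\R$ is a finite union of points and
intervals. A definable family of non-empty sets has a definable
selection. Definable sets and functions admit finite analytic cell
decompositions. The cardinalities of the finite members of a definable
family are bounded. See \cite{DM1,DM2}.

(D2) If $f(a,x)$ is subanalytic, then the set of $a$ for which
$f(a,\cdot)$ is integrable is subanalytic. On this set
$\int f(a,x)\,dx$ is a polynomial in subanalytic functions and their
logarithms, and so is definable \cite{CLR}.

(D3) A positive subanalytic function of $\rho\in(0,1]$ exceeds some
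power $\rho^N$ for small $\rho$ \cite{DM2}.

(D4) Consider a uniformly bounded subanalytic family of sets
$Z\subset\R^n$ of dimension at most $m$. The $m$-dimensional measure
$|Z|_m$ is bounded over the family. If no coordinate projection of $Z$
to $\R^m$ contains a ball of radius $r$, then $|Z|_m\le Cr$. Indeed, by
the area formula and (D1), $|Z|_m$ is at most a constant times the sum
of the measures of these projections. Each projection lies within
distance $r$ of its boundary, which can be covered by $Cr^{1-m}$ balls
of radius $r$ \cite{YC}.

\begin{lemma}\label{thin}
Let $F(a,x)\in\R^j$ and $g_0(a,x),g_1(a,x)\ge0$ be continuous
subanalytic functions on a product of tori. Suppose that for all $a$ and
$y$
$$
\dim\{x:F=y,\ g_1>0\}\le m,\qquad\dim\{x:F=y,\ g_1>0,\ g_0=0\}<m .
$$
Then for every integer $N$ there is $N'$ such that, for all $a,y$ and
all sufficiently small $\rho$,
$$
|\{x:F=y,\ g_1\ge\rho,\ g_0\le\rho^{N'}\}|_m\le C\rho^N .
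$$
\end{lemma}
\begin{proof}
Put $Z(a,y,\rho,\sigma)=\{x:F=y,\ g_1\ge\rho,\ g_0\le\sigma\}$. Let
$\sigma(\rho)$ be the supremum of those $\sigma\in[0,1]$ for which no
coordinate projection of $Z(a,y,\rho,\sigma)$ to $\R^m$, for any $a$ and
$y$, contains a ball of radius $\rho^N$. This function is subanalytic.
If it vanished at some $\rho$, then by compactness a projection of some
$Z(a,y,\rho,0)$ would contain a ball, contrary to the hypothesis. So it
is positive, and (D3) gives $\sigma(\rho)>\rho^{N'}$ for small $\rho$.
Now apply (D4).
\end{proof}

\end{document}
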